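\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Dep}{\operatorname{D}}
\newcommand{\VSp}{\operatorname{VSp}}
\newcommand{\TSp}{\operatorname{TSp}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\imply}[2]{\textbf{(#1)$\rightarrow$(#2)}}

\begin{document}

\title{Variable Space and Depth of Resolution Refutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relation between two measures of propositional refutations, variable space and depth. We prove that a CNF formula with $n$ variables that can be refuted in variable space $s$ has a resolution refutation of depth $O(s^3\log n)$. The best previous bound was exponential in $s$. It follows that variable space, total space and depth are polynomially equivalent up to factors of $\log n$, which answers a question of Razborov. We also show that the exponent $3$ is optimal, by constructing formulas of variable space at most $s$ and depth $\Omega(s^3\log n/\log^2 s)$. Both proofs treat a refutation as a play of Dalmau's pebble-relation game. As a further application, constraint satisfaction for templates with $(j,k)$-path duality is solvable in polylogarithmic space even when the template is part of the input.
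\end{abstract}

\maketitle

\section{Introduction}

A resolution refutation of a CNF formula can be carried out on a blackboard, by copying clauses of the formula, deriving new clauses from those on the board, and erasing what is no longer needed. The study of the memory that this takes was begun by Esteban and Tor\'an~\cite{ET} and by Alekhnovich, Ben-Sasson, Razborov and Wigderson~\cite{ABRW} (see~\cite{Nordstrom} for a survey). One may count the clauses on the board, the occurrences of literals, or the distinct variables. The resulting measures are \emph{clause space}, \emph{total space} and \emph{variable space}. The last of these does not depend on how information is written down, and it is the measure through which pebbling bounds are turned into space bounds and trade-offs in~\cite{BN}.

A measure of a different kind is \emph{depth}, the largest number of inferences on a path of the refutation. Equivalently, it is the number of variables of an unknown assignment that must be inspected in order to find a falsified clause. As an illustration, take the formula
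$$x_1\wedge(\neg x_1\vee x_2)\wedge\cdots\wedge(\neg x_{n-1}\vee x_n)\wedge\neg x_n .$$
Deriving $x_1,x_2,\dots,x_n$ in turn refutes it in variable space $2$. A falsified clause is found by binary search for a place where this sequence passes from true to false, and the depth is $\lceil\log(n+1)\rceil$.

Variable space never exceeds depth~\cite{Urquhart}. Razborov~\cite{Razborov18} proved that total space and depth are equivalent, in the sense that each is bounded by a polynomial in the other and $\log n$, and he asked whether the same is true of variable space and depth. Binary search along a refutation of variable space $s$ and length $L$ gives depth $O(s\log L)$, so the answer is positive for refutations that are not too long~\cite{Razborov18}. However, a board with $s$ variables can hold any of $2^{2^s}$ Boolean functions, and in general this argument gives only
$$O(s\,2^s+s^2\log n).$$
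Long refutations cannot simply be ignored. Razborov constructed formulas of variable space $s$ for which every refutation of variable space $o(s^2)$ has length $2^{2^{\Omega(s)}}$. These formulas have depth $\Omega(s^2)$, so the dependence of depth on variable space was known to lie between quadratic and exponential. For Tseitin formulas the two measures agree up to a logarithmic factor~\cite{GTT}. An account of the known relations among the measures is given by Papamakarios and Razborov~\cite{PR}.

The aim of this paper is to answer Razborov's question. We show that variable space $s$ implies depth $O(s^3\log n)$, whatever the length of the refutation. Hence variable space is equivalent to depth and to total space, and clause space is bounded by a polynomial in variable space and $\log n$. We also show that the dependence on $s$ really is cubic. For large $s$ and $s^4\leq n\leq 2^s$ we give formulas that meet our upper bound within a factor $O(\log^2 s)$.

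Our starting point is the pebble-relation game, which Dalmau~\cite{Dalmau} introduced in order to characterize linear Datalog and obstructions of bounded pathwidth. In this game the Duplicator holds a \emph{set} of partial solutions, and never has to commit to one of them. As a result, a win for the Spoiler is a single sequence of relations, with no branching. A refutation of small variable space is such a sequence. The sequence may be very long, but its relations have few possible domains, and each domain has few assignments. We search it using only these two facts. In place of halving the length of an interval, we halve the number of distinct domains that occur in it. Each such step is achieved by a vote among the domains, in the manner of the halving algorithm of online learning~\cite{Littlestone}. For the lower bound we construct a sequence of relations, indexed by tuples of permutations, on which this search is nearly optimal. We then encode it with few variables by Razborov's method of hardness condensation~\cite{Razborov16,Razborov18}.

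The upper bound holds over any finite domain, and in the last part of the paper we apply it to homomorphism problems. We show that an obstruction of bounded pathwidth can be replaced by one of polylogarithmic tree-depth. This gives a polylogarithmic-space algorithm that works uniformly for all templates with $(j,k)$-path duality.

\section{Basic Definitions}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. The restriction of a map $f$ to a set $I$ is written $f_{|I}$.

A \emph{constraint system} $S$ consists of a finite set $X$ of variables, a finite domain $B$, and finitely many constraints. A constraint is given by a set $Y\subseteq X$, its \emph{scope}, and a set of allowed maps $Y\to B$. An \emph{assignment} is a map $f:I\to B$ with $I\subseteq X$. It \emph{violates} a constraint with scope $Y$ if $Y\subseteq I$ and $f_{|Y}$ is not allowed. It is \emph{consistent} if it violates no constraint. Clauses are assumed not to contain complementary literals, and a CNF formula is regarded as a constraint system over $\{0,1\}$ with one constraint for each clause.

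A \emph{decision tree} for $S$ is a rooted tree in which each internal node queries a variable and has one child for each element of $B$. No variable is queried twice on a branch, so every node determines an assignment. The tree \emph{refutes} $S$ if the assignments of all its leaves are inconsistent. We write $\Dep(S)$ for the least depth of a tree that refutes $S$. For a CNF formula $F$ it is well known that $\Dep(F)$ is the least depth of a resolution refutation of $F$ (see~\cite{Urquhart}).

To define space we use refutations in the following form. A \emph{configuration} is a set of clauses. A \emph{refutation} of $F$ of \emph{length} $L$ is a sequence of configurations $M_0,\dots,M_L$ such that $M_0=\emptyset$, $M_L$ contains the empty clause, and each $M_t$ comes from $M_{t-1}$ by one of the following steps:
\begin{itemize}
\item adding a clause of $F$ (download);
\item adding a resolvent of two clauses of $M_{t-1}$ (inference);
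\item removing a clause (erasure).
\end{itemize}
The \emph{variable space}, \emph{clause space} and \emph{total space} of the refutation are, respectively, the largest number of distinct variables, of clauses, and of occurrences of literals in one of its configurations. We write $\VSp(F)$ and $\TSp(F)$ for the least variable space and the least total space of a refutation of $F$. Clearly $\VSp(F)\leq\TSp(F)$.

We close this section with a standard fact~\cite{ET,Urquhart,Razborov18}.

\begin{proposition}\label{pro:traverse}
If $\Dep(F)\leq r$, then $F$ has a refutation that has, simultaneously, variable space at most $r$, clause space at most $r+2$, total space at most $r(r+2)$, and length $O(2^r)$.
\end{proposition}

\begin{proof}
Traverse a refuting tree depth first, producing for each node a clause falsified by its assignment. At a leaf, download one. At a node that queries $x$, resolve the clauses of the two children if both mention $x$, and otherwise take one that does not; then erase what is no longer needed. Each node costs at most three steps. At any moment the configuration holds at most one clause for each proper ancestor of the current node, together with one clause at a leaf or at most three at an internal node. All its variables are queried on one branch.
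\end{proof}

\section{Pebble-Relation Games}

We state the game of~\cite{Dalmau} for constraint systems. In each round the Spoiler enlarges a set of at most $j$ pebbled variables to at most $k$, and then shrinks it again. The Duplicator maintains a set of assignments to the pebbled variables. It never hurts the Duplicator to keep as many assignments as the rules permit, so we build this reply into the definition. This is the form of the game given by the complete strategies of~\cite{Dalmau}.

\begin{definition}
Let $1\leq j\leq k$. A \emph{$(j,k)$-play} on a constraint system $S$ is a sequence $I_0,J_1,I_1,\dots,J_L,I_L$ of sets of variables such that $I_0=\emptyset$ and, for every $t\in[L]$,
$$I_{t-1}\cup I_t\subseteq J_t,\qquad |I_t|\leq j,\qquad |J_t|\leq k .$$
The \emph{relations} $T_0,\dots,T_L$ of the play are defined as follows. The only element of $T_0$ is the empty assignment, and
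\begin{equation}\label{eq:step}
T_t=\{f_{|I_t}\;:\; f:J_t\to B\text{ is consistent and } f_{|I_{t-1}}\in T_{t-1}\}.
\end{equation}
The Spoiler \emph{wins the $(j,k)$-game} on $S$ if $T_L=\emptyset$ for some $(j,k)$-play.
\end{definition}

On CNF formulas the game measures variable space. The verification is routine, and a game characterization of variable space already appears in~\cite{GTT}.

\begin{lemma}\label{le:game}
For a CNF formula $F$ and an integer $s\geq 1$, the following are equivalent:
\begin{enumerate}
\item $F$ has a refutation of variable space at most $s$.
\item The Spoiler wins the $(s,s)$-game on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
\imply{1}{2} Let $M_0,\dots,M_L$ be the refutation. Let $I_t$ be the set of variables of $M_t$, and let $J_t=I_{t-1}\cup I_t$. One of $I_{t-1}$ and $I_t$ contains the other, so this is an $(s,s)$-play. By induction, every assignment in $T_t$ satisfies $M_t$. Indeed, inference and erasure are sound, and a consistent assignment to $J_t$ satisfies the clause downloaded at step $t$, if there is one. Hence $T_L=\emptyset$.

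\imply{2}{1} To \emph{eliminate} a variable $x$ from a configuration, add all non-tautological resolvents on $x$ and then erase the clauses that mention $x$. An assignment to the other variables satisfies the new configuration if and only if it extends to one that satisfies the old configuration.

Given a winning play, we derive for each $t$ a configuration with variables in $I_t$ whose satisfying assignments with domain $I_t$ are exactly those in $T_t$. For $t=0$ it is the empty configuration. To pass from $t-1$ to $t$, download all clauses of $F$ whose variables lie in $J_t$ and eliminate the variables of $J_t\setminus I_t$. The configuration obtained for $t=L$ is unsatisfiable, so eliminating its variables produces the empty clause. The variables of every configuration used lie in some $J_t$.
\end{proof}

The first implication uses nothing about resolution except soundness. It remains true if configurations consist of arbitrary Boolean functions and an inference may add any consequence of the current configuration.

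\section{Chains of Relations}

In this section we keep only the sequence of relations of a play, and we charge one query for the values of all the variables in a set $I_t$.

\begin{definition}
A \emph{chain} consists of a finite set $V$ of \emph{sites}, a finite nonempty set $\Sigma_u$ of \emph{values} for each $u\in V$, and a sequence
$$(v_0,T_0),\dots,(v_L,T_L),\qquad v_t\in V,\quad T_t\subseteq\Sigma_{v_t},$$
with $T_0=\Sigma_{v_0}$ and $T_L=\emptyset$. The indices $0,\dots,L$ are called \emph{times}. A \emph{valuation} $\alpha$ gives each site $u$ a value $\alpha(u)\in\Sigma_u$. It determines the bits
$$\beta_t=\begin{cases}1&\text{if }\alpha(v_t)\in T_t,\\ 0&\text{otherwise.}\end{cases}$$
A \emph{break} is a time $t\geq 1$ with $\beta_{t-1}=1$ and $\beta_t=0$.
\end{definition}

Since $\beta_0=1$ and $\beta_L=0$, every valuation has a break. Suppose that the chain is known and the valuation is not, and that a \emph{query} to a site $u$ reveals $\alpha(u)$. The next theorem shows that a break can be found at a cost that does not depend on $L$.

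\begin{theorem}\label{the:search}
In a chain with $N$ sites, each having at most $q$ values, a break can be found with at most
$$(4\lfloor\log q\rfloor+6)(\lfloor\log N\rfloor+1)$$
adaptive queries.
\end{theorem}

\begin{proof}
A \emph{descent} is a pair of times $(a,b)$ with $a<b$, $\beta_a=1$ and $\beta_b=0$. The \emph{weight} of a pair of times $a<b$ is
$$w(a,b)=|\{v_t: a<t<b\}| .$$
The pair $(0,L)$ is a descent of weight at most $N$. If $(a,b)$ is a descent of weight $0$, then $b=a+1$ and $b$ is a break. It is therefore enough to apply the following claim at most $\lfloor\log N\rfloor+1$ times.

\begin{claim}\label{cl:halve}
Given a descent $(a,b)$ of weight $m\geq 1$, a descent of weight at most $\lfloor m/2\rfloor$ can be found with at most $4\lfloor\log q\rfloor+6$ queries.
\end{claim}

Let $U=\{v_t:a<t<b\}$ and $g=\lfloor m/2\rfloor+1$. Thus $|U|=m$ and $m/2<g\leq m$.

We first cut the interval into blocks. Put $c_0=a$. If $c_{i-1}$ has been defined and $w(c_{i-1},b)\geq g$, let $c_i$ be the least time for which the set
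$$U_i=\{v_t:c_{i-1}<t\leq c_i\}$$
has $g$ elements. Then $c_i<b$ and $w(c_{i-1},c_i)=g-1$. The process stops at some $c_M$ with $M\geq 1$ and $w(c_M,b)\leq g-1$. Query $v_{c_M}$. If $\beta_{c_M}=1$, return $(c_M,b)$. From now on we may assume that
\begin{equation}\label{eq:ends}
\beta_{c_0}=1\quad\text{and}\quad\beta_{c_M}=0 .
\end{equation}
For $i\in[M]$, \emph{block $i$} is the set of times from $c_{i-1}$ to $c_i$, both included. A descent whose two times lie in one block has weight at most $g-1=\lfloor m/2\rfloor$, and we shall find such a descent. For every $i\in[M]$ and $u\in U_i$, fix a time $t(i,u)$ with $c_{i-1}<t(i,u)\leq c_i$ and $v_{t(i,u)}=u$.

For every $u\in U$ we maintain a set $C_u\subseteq\Sigma_u$, initially equal to $\Sigma_u$, with the following property.
\begin{itemize}
\item[($*$)] For every $y\in\Sigma_u\setminus C_u$ we have recorded a pair of times, lying in one block, that is a descent if $\alpha(u)=y$.
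\end{itemize}
We do not require that $\alpha(u)\in C_u$. On the contrary, the aim is to make one of the sets $C_u$ empty. As soon as this happens we query $u$, and ($*$) supplies the required descent.

While all the sets $C_u$ are nonempty we proceed in rounds. At the start of a round, say that a site $u\in U_i$ \emph{votes $1$} in block $i$ if
$$|C_u\cap T_{t(i,u)}|\geq |C_u|/2,$$
and that it \emph{votes $0$} otherwise. Block $i$ is \emph{high} if at least $g/2$ sites of $U_i$ vote $1$ in it, and \emph{low} otherwise. Add a fictitious high block $0$ and a fictitious low block $M+1$. There is then an index $i\in\{0,\dots,M\}$ such that block $i$ is high and block $i+1$ is low. Finding it requires no query. Now query $v_{c_i}$. There are two cases.
\begin{itemize}
\item Suppose that $\beta_{c_i}=1$. By~\eqref{eq:ends} we have $i<M$, so block $i+1$ is not fictitious. For every $u\in U_{i+1}$ replace $C_u$ by $C_u\cap T_{t(i+1,u)}$. If $\alpha(u)$ is one of the values removed, then $\beta_{t(i+1,u)}=0$, and $(c_i,t(i+1,u))$ is a descent in block $i+1$. Record this pair for those values. Since block $i+1$ is low, at least $g/2$ of its sites voted $0$, and for each of them $C_u$ loses at least half of its elements.
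\item Suppose that $\beta_{c_i}=0$. By~\eqref{eq:ends} we have $i>0$, so block $i$ is not fictitious. For every $u\in U_i$ replace $C_u$ by $C_u\setminus T_{t(i,u)}$. If $\alpha(u)$ is one of the values removed, then $\beta_{t(i,u)}=1$. This forces $t(i,u)<c_i$, and $(t(i,u),c_i)$ is a descent in block $i$. Record this pair for those values. Since block $i$ is high, at least $g/2$ of its sites voted $1$, and for each of them $C_u$ loses at least half of its elements.
\end{itemize}
Thus a round costs one query, preserves ($*$), and halves at least $g/2>m/4$ of the $m$ sets $C_u$. Let $\ell=\lfloor\log q\rfloor+1$. A set that has been halved $\ell$ times has at most $q/2^\ell<1$ elements. In $4\ell$ rounds there would be more than $\ell m$ halvings, so some set is empty after at most $4\ell$ rounds. Counting the query to $v_{c_M}$ and the final query, we use at most $4\ell+2$ queries. This proves the claim and the theorem.
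\end{proof}

We now show that the product of the two logarithms in Theorem~\ref{the:search} is nearly necessary. Given values for some of the sites, we say that they \emph{exhibit a break} if, for some $t$, both $v_{t-1}$ and $v_t$ have values, the first in $T_{t-1}$ and the second outside $T_t$.

\begin{theorem}\label{the:hardchain}
For all integers $K\geq 2$ and $H\geq 1$ there is a chain with $K^H$ sites, each having at most $HK^K$ values, together with a strategy that answers any $H(K-1)$ adaptive queries to distinct sites without exhibiting a break.
\end{theorem}

\begin{proof}
Write the permutations of $[K]$ as sequences of length $K$, and order them lexicographically. The set of sites is $[K]^H$. The times are the tuples $\tau=(\tau_1,\dots,\tau_H)$ of permutations, again in lexicographic order. The site at time $\tau$ is the tuple of last entries,
$$v_\tau=(\tau_1(K),\dots,\tau_H(K)).$$
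A value of a site $u=(u_1,\dots,u_H)$ is a pair $(i,\sigma)$, where $i\in[H]$ and $\sigma$ is a sequence of at most $K-1$ distinct elements of $[K]$ whose last entry is $u_i$. There are at most $HK^K$ such pairs.

Let $(i,\sigma)$ be a value of $u=v_\tau$. The element $u_i$ has position $K$ in $\tau_i$ and an earlier position in $\sigma$. Hence $\sigma$ is not a prefix of $\tau_i$, and $\tau_i$ is either smaller than all the permutations with prefix $\sigma$ or larger than all of them. We put $(i,\sigma)$ in $T_\tau$ exactly in the first case. At the first time every $\tau_i$ is the least permutation, so $T_\tau$ contains all values. At the last time every $\tau_i$ is the greatest permutation, so $T_\tau$ is empty. Thus we have defined a chain.

The strategy maintains sequences $\rho_1,\dots,\rho_H$, each consisting of at most $K-1$ distinct elements of $[K]$. Initially they are empty. Call $\rho_i$ \emph{complete} if it has length $K-1$. When $u$ is queried, let $i$ be the least index such that $\rho_i$ is incomplete or contains $u_i$. If $\rho_i$ does not contain $u_i$, append $u_i$ to it. Answer $(i,\sigma)$, where $\sigma$ is the prefix of $\rho_i$ that ends with $u_i$. A query appends at most one element. So some sequence is incomplete before each of the first $H(K-1)$ queries, and the index $i$ exists.

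After the last query, extend each $\rho_i$ to a permutation $\pi_i$, and let $z_i=\pi_i(K)$. Suppose that $u$ received the answer $(i,\sigma)$. For $e<i$ the sequence $\rho_e$ was then complete and omitted $u_e$, so $u_e=z_e$. Since $u_i$ occurs in $\rho_i$, we have $u_i\neq z_i$. Moreover, $\sigma$ is a prefix of $\pi_i$. We conclude that
\begin{itemize}
\item[(i)] $i$ is the least index with $u_i\neq z_i$;
\item[(ii)] for every time $\tau$ with $v_\tau=u$, we have $\tau_i<\pi_i$ if $(i,\sigma)\in T_\tau$, and $\tau_i>\pi_i$ otherwise.
\end{itemize}

Assume that the answers exhibit a break at consecutive times $\tau<\tau'$. Let $i$ and $i'$ be the indices in the answers to $v_\tau$ and $v_{\tau'}$. By (ii),
\begin{equation}\label{eq:break}
\tau_i<\pi_i\quad\text{and}\quad\tau'_{i'}>\pi_{i'} .
\end{equation}
Let $\ell$ be the first coordinate in which $\tau$ and $\tau'$ differ. Then $\tau'_\ell$ is the immediate successor of $\tau_\ell$. For $e>\ell$, $\tau_e$ is the greatest permutation and $\tau'_e$ is the least. So~\eqref{eq:break} gives $i,i'\leq\ell$. The sites $v_\tau$ and $v_{\tau'}$ agree in all coordinates before $\ell$. If one of $i,i'$ is less than $\ell$, then $i=i'$ by (i), and $\tau_i=\tau'_i$ contradicts~\eqref{eq:break}. Otherwise $i=i'=\ell$ and $\tau_\ell<\pi_\ell<\tau'_\ell$, which is impossible because $\tau_\ell$ and $\tau'_\ell$ are consecutive.
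\end{proof}

\section{Depth of Refutations}

We now translate the two theorems of the previous section back to constraint systems.

\begin{theorem}\label{the:gamedepth}
Let $S$ be a constraint system with $n$ variables and a domain of size $d\geq 2$. If the Spoiler wins the $(j,k)$-game on $S$, then
$$\Dep(S)\leq j\,(4j\log d+6)\,(j\log(n+1)+1)+k .$$
\end{theorem}

\begin{proof}
Let $I_0,J_1,I_1,\dots,J_L,I_L$ be a winning play, with relations $T_0,\dots,T_L$. Take as sites the sets of at most $j$ variables, and as values of a site $I$ the assignments with domain $I$. Then $(I_0,T_0),\dots,(I_L,T_L)$ is a chain with at most $(n+1)^j$ sites, each having at most $d^j$ values.

An assignment $f$ to all the variables gives the valuation $\alpha(I)=f_{|I}$, and a query to a site amounts to at most $j$ queries to variables. Use Theorem~\ref{the:search} to find a break $t$, and then query the variables of $J_t$. Throughout, variables whose values are already known are not queried again. We have $f_{|I_{t-1}}\in T_{t-1}$ and $f_{|I_t}\notin T_t$, so $f_{|J_t}$ is inconsistent by~\eqref{eq:step}. This procedure is therefore a decision tree of the stated depth that refutes $S$.
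\end{proof}

Putting together Proposition~\ref{pro:traverse}, Lemma~\ref{le:game} and Theorem~\ref{the:gamedepth}, we arrive at our main theorem.

\begin{theorem}\label{the:main}
Every unsatisfiable CNF formula $F$ with at most $n$ variables, $n\geq 2$, satisfies
$$\VSp(F)\;\leq\;\Dep(F)\;\leq\;O\bigl(\VSp(F)^3\log n\bigr).$$
In particular, for a family $(F_n)$ of unsatisfiable CNF formulas in which $F_n$ has at most $n$ variables, the following are equivalent:
\begin{enumerate}
\item $\VSp(F_n)\leq(\log n)^{O(1)}$.
\item The Spoiler wins the $(s,s)$-game on $F_n$ for some $s\leq(\log n)^{O(1)}$.
\item $\Dep(F_n)\leq(\log n)^{O(1)}$.
\item $\TSp(F_n)\leq(\log n)^{O(1)}$.
\item $F_n$ has a refutation of variable space $(\log n)^{O(1)}$ and length $2^{(\log n)^{O(1)}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first inequality is part of Proposition~\ref{pro:traverse}. Let $s=\VSp(F)$. If $s=0$, then $F$ contains the empty clause and $\Dep(F)=0$. Otherwise Lemma~\ref{le:game} and Theorem~\ref{the:gamedepth} give
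$$\Dep(F)\leq s(4s+6)(s\log(n+1)+1)+s .$$
The same two results give \imply{1}{2} and \imply{2}{3}. Proposition~\ref{pro:traverse} shows that (3) implies (4) and (5), and each of these implies (1).
\end{proof}

The exponent in Theorem~\ref{the:main} cannot be lowered.

\begin{theorem}\label{the:lower}
There is a constant $c>0$ such that, for every sufficiently large integer $s$ and every integer $n$ with $s^3\leq n\leq 2^s$, some unsatisfiable CNF formula $F$ with at most $n$ variables satisfies
$$\VSp(F)\leq s\qquad\text{and}\qquad\Dep(F)\geq c\,\frac{s^3\log(2n/s^3)}{\log^2 s}.$$
\end{theorem}

For $n=s^3$ we obtain formulas of variable space at most $n^{1/3}$ and depth $\Omega(n/\log^2 n)$. So for no $\varepsilon>0$ is depth bounded by $\VSp(F)^{3-\varepsilon}(\log n)^{O(1)}$. For $n\geq s^4$ the lower bound is $\Omega(s^3\log n/\log^2 s)$.

\begin{proof}
We shall encode the chain of Theorem~\ref{the:hardchain} by a formula. The chain has far more than $n$ sites, so different sites have to share variables. Following~\cite{Razborov16,Razborov18} (see also~\cite{BerkholzN}), we arrange the sharing by means of an expander. Put
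$$\Delta=\lfloor s/2\rfloor,\qquad K=\Bigl\lfloor\frac{\Delta}{20\log\Delta}\Bigr\rfloor,\qquad\mu=\lfloor\log(2n/s^3)\rfloor,\qquad H=\mu K,\qquad r=H(K-1).$$
Then $1\leq\mu\leq s$. Let $(v_0,T_0),\dots,(v_L,T_L)$ be the chain of Theorem~\ref{the:hardchain} for $K$ and $H$, and let $N$ be its number of sites. For large $s$ we have, for every site $u$,
\begin{equation}\label{eq:sizes}
\log N=\mu K\log K\leq\frac{\mu\Delta}{20},\qquad\log|\Sigma_u|\leq 2\log s+\frac{\Delta}{20}\leq\Bigl\lfloor\frac{\Delta}{10}\Bigr\rfloor .
\end{equation}

The first two claims are standard probabilistic constructions. The first one is the usual way of obtaining a resilient function from a linear code~\cite{Chor}.

\begin{claim}\label{cl:code}
For every site $u$ there is a map $G_u:\{0,1\}^\Delta\to\Sigma_u$ that remains surjective whenever at most $\Delta/4$ of its arguments are fixed.
\end{claim}

Let $b=\lfloor\Delta/10\rfloor$ and choose a uniformly random $b\times\Delta$ matrix over $\mathbb{F}_2$. The sum of a given nonempty set of rows is uniformly distributed. By Hoeffding's inequality it has at most $\Delta/4$ ones with probability at most $e^{-\Delta/8}$. Since $2^be^{-\Delta/8}<1$, there is a matrix in which all these sums have more than $\Delta/4$ ones. Its rows remain independent after any $\Delta/4$ or fewer columns are deleted. So the linear map $\mathbb{F}_2^\Delta\to\mathbb{F}_2^b$ that it defines remains surjective when at most $\Delta/4$ arguments are fixed. By~\eqref{eq:sizes} we can compose it with a surjection onto $\Sigma_u$. This proves the claim.

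\begin{claim}\label{cl:expander}
One can assign to every site $u$ a set $\Gamma(u)$ of $\Delta$ of the $n$ variables so that, writing $\Gamma(W)=\bigcup_{u\in W}\Gamma(u)$, every set $W$ of at most $r$ sites satisfies $|\Gamma(W)|\geq\frac{15}{16}\Delta|W|$.
\end{claim}

Take $\Delta$ disjoint groups of $p=\lfloor n/\Delta\rfloor$ variables each. We have $p\geq n/s\geq 2^{\mu-1}s^2$ and $r\leq\mu K^2$. Since $\log\mu\leq\mu/5+2$, and since $s/K$ tends to infinity with $s$, for large $s$ we get
$$\log(p/r)\geq\mu-1-\log\mu+2\log(s/K)\geq\tfrac45\mu+32 .$$
Form each $\Gamma(u)$ by choosing one variable from each group, uniformly and independently. Fix a set $W$ of $z$ sites, $1\leq z\leq r$, and reveal its $\Delta z$ choices one at a time. Whatever the earlier choices were, a choice repeats one of them with probability at most $r/p$. If $W$ violates the claim, then more than $\Delta z/16$ of the choices are repetitions. This has probability at most
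$$2^{\Delta z}(r/p)^{\Delta z/16}\leq 2^{-(\mu/20+1)\Delta z}.$$
By~\eqref{eq:sizes} there are at most $2^{\mu\Delta z/20}$ sets of $z$ sites. The total probability of failure is therefore at most $\sum_{z=1}^r2^{-\Delta z}<1$, which proves the claim.

We can now define the formula. Fix an order on each $\Gamma(u)$. For an assignment $f$ whose domain contains $\Gamma(u)$, write $G_u(f)$ for the result of applying $G_u$ to the values of $f$ on $\Gamma(u)$. For every $t\in[L]$ and every assignment $f$ with domain $\Gamma(v_{t-1})\cup\Gamma(v_t)$ such that
$$G_{v_{t-1}}(f)\in T_{t-1}\quad\text{and}\quad G_{v_t}(f)\notin T_t,$$
the formula $F$ contains the clause on exactly these variables that is falsified by $f$.

\begin{claim}\label{cl:space}
$F$ is unsatisfiable and $\VSp(F)\leq s$.
\end{claim}

Consider the play with $I_0=\emptyset$, $I_{t+1}=\Gamma(v_t)$ and $J_{t+1}=I_t\cup I_{t+1}$ for $0\leq t\leq L$. It is an $(s,s)$-play because $2\Delta\leq s$. Let $R_0,\dots,R_{L+1}$ be its relations. Every $f\in R_{t+1}$ satisfies $G_{v_t}(f)\in T_t$. For $t=0$ this holds because $T_0=\Sigma_{v_0}$, and the clauses introduced for $t$ carry it from $t-1$ to $t$. As $T_L=\emptyset$, we get $R_{L+1}=\emptyset$, and Lemma~\ref{le:game} proves the claim.

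\begin{claim}\label{cl:depth}
$\Dep(F)\geq\Delta r/16$.
\end{claim}

Suppose that a decision tree of depth less than $\Delta r/16$ refutes $F$. We walk down from its root. Let $Q$ be the set of variables queried so far. We maintain a set $W$ of sites and an assignment $f$, with domain $Q\cup\Gamma(W)$ and extending the assignment of the current node, such that:
\begin{itemize}
\item[(a)] $|W|<r$ and $|Q\cup\Gamma(W)|\leq|Q|+\frac78\Delta|W|$;
\item[(b)] for every site $u\notin W$, at most $\Delta/8$ variables of $\Gamma(u)$ lie in $Q\cup\Gamma(W)$;
\item[(c)] the sites submitted so far to the strategy of Theorem~\ref{the:hardchain} are those of $W$, and the answer given to each $u\in W$ was $G_u(f)$.
\end{itemize}
At the root $Q$, $W$ and $f$ are empty. Suppose that the tree queries $x$, and let $Q'=Q\cup\{x\}$. Then $|Q'|<\Delta r/16$. Start with $W'=W$. As long as there is a site $u\notin W'$ such that more than $\Delta/8$ variables of $\Gamma(u)$ lie in $Q'\cup\Gamma(W')$, add one such site to $W'$. An addition enlarges $Q'\cup\Gamma(W')$ by at most $\frac78\Delta$, so throughout this process
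$$|Q'\cup\Gamma(W')|\leq|Q'|+\tfrac78\Delta|W'| .$$
If $|W'|$ reached $r$, Claim~\ref{cl:expander} would give $|Q'|\geq\Delta r/16$. Hence the process ends with $|W'|<r$, and (a) and (b) hold for $Q'$ and $W'$.

Next we order the new sites. Let $Z$ be any nonempty set of at most $r$ sites. The number of variables that belong to $\Gamma(u)$ for exactly one $u\in Z$ is at least
$$2|\Gamma(Z)|-\Delta|Z|\geq\tfrac78\Delta|Z| .$$
So for some $u\in Z$ at most $\Delta/8$ variables of $\Gamma(u)$ lie in $\Gamma(Z\setminus\{u\})$. By repeatedly removing such a site, and reversing the order of removal, we list $W'\setminus W$ as $u^1,\dots,u^z$ in such a way that
$$|\Gamma(u^i)\cap\Gamma(\{u^1,\dots,u^{i-1}\})|\leq\Delta/8\quad\text{for all }i .$$
For $i=1,\dots,z$ in turn, submit $u^i$ to the strategy, and extend $f$ to $\Gamma(u^i)$ so that $G_{u^i}(f)$ equals the answer. The strategy does answer, because $|W'|<r$. The extension exists by Claim~\ref{cl:code}, because at most $\Delta/4$ variables of $\Gamma(u^i)$ have a value at that moment: at most $\Delta/8$ in $Q\cup\Gamma(W)$, by (b), and at most $\Delta/8$ in $\Gamma(\{u^1,\dots,u^{i-1}\})$. Finally, set $f(x)=0$ if $x$ still has no value, and move to the child given by $f(x)$. Now (c) also holds for $W'$.

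When we reach a leaf, $f$ falsifies a clause introduced for some $t$. All the variables of $\Gamma(v_{t-1})$ and $\Gamma(v_t)$ then have values, so $v_{t-1}$ and $v_t$ belong to $W$ by (b). By (c) the answers of the strategy exhibit a break, contrary to Theorem~\ref{the:hardchain}. This proves the claim.

Since $\Delta r=\Delta\mu K(K-1)=\Omega(\mu s^3/\log^2s)$ and $\mu\geq\frac12\log(2n/s^3)$, the theorem follows from Claims~\ref{cl:space} and~\ref{cl:depth}.
\end{proof}

\section{Applications in Computational Complexity}

We give two applications of the upper bound. The first concerns the other measures of refutations, and the second concerns the problems for which the pebble-relation game was designed.

\subsection{Space and length}

The following statement is immediate from Theorem~\ref{the:main} and Proposition~\ref{pro:traverse}.

\begin{proposition}\label{pro:simultaneous}
Let $F$ be a CNF formula with $n\geq 2$ variables that has a refutation of variable space $s\geq 1$. Then $F$ has a refutation that has, simultaneously, variable space and clause space $O(s^3\log n)$, total space $O(s^6\log^2n)$, and length $n^{O(s^3)}$.
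\end{proposition}

Thus the doubly exponential length that Razborov~\cite{Razborov18} proved necessary in variable space $o(s^2)$ can always be avoided in variable space $O(s^3\log n)$. By the remark after Lemma~\ref{le:game}, the given refutation may use any sound rules of inference, for instance those of polynomial calculus, cutting planes or a Frege system. The refutation obtained is still in resolution.

\subsection{Uniform constraint satisfaction}

Let $\bA$ and $\bB$ be finite relational structures over the same vocabulary, with universes $A$ and $B$. We write $\bA\to\bB$ if there is a homomorphism from $\bA$ to $\bB$. The homomorphisms are the solutions of a constraint system $S(\bA,\bB)$ with variables $A$ and domain $B$. It has one constraint for each tuple of each relation $R^{\bA}$, which requires the image of that tuple to be in $R^{\bB}$.

Following~\cite{Dalmau}, a structure has \emph{pathwidth at most $(j,k)$} if its universe is covered by a sequence of sets of size at most $k$ such that consecutive sets share at most $j$ elements, every tuple of every relation lies within one of the sets, and the sets containing any given element are consecutive. The template $\bB$ has \emph{$(j,k)$-path duality} if, whenever $\bA\not\to\bB$, there is a structure $\bP$ of pathwidth at most $(j,k)$ with $\bP\to\bA$ and $\bP\not\to\bB$. A structure has \emph{tree-depth at most $r$} if its universe can be arranged as a rooted forest, with at most $r$ nodes on each branch, so that every tuple of every relation lies on a branch.

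\begin{theorem}\label{the:treedepth}
Let $1\leq j\leq k$ and $|A|,|B|\geq 2$. Suppose that some structure of pathwidth at most $(j,k)$ has a homomorphism to $\bA$ and none to $\bB$. Then, for some $r=O(j^3\log|A|\log|B|+k)$, we have $\Dep(S(\bA,\bB))\leq r$, and some structure of tree-depth at most $r$ has a homomorphism to $\bA$ and none to $\bB$.
\end{theorem}

\begin{proof}
The Spoiler wins the $(j,k)$-game on $S(\bA,\bB)$. This is shown in~\cite{Dalmau}, and we recall the reason. Let $\bP$ be the given structure, let $P_1,\dots,P_L$ be the sets witnessing its pathwidth, and let $g$ be a homomorphism from $\bP$ to $\bA$. Play $J_t=g(P_t)$ and $I_t=g(P_t\cap P_{t+1})$, where $P_{L+1}=\emptyset$. If $T_L$ were nonempty, then~\eqref{eq:step} would give consistent assignments $f_t:J_t\to B$ such that $f_t$ and $f_{t+1}$ agree on $I_t$. The maps $f_t\circ g_{|P_t}$ would combine into a homomorphism from $\bP$ to $\bB$.

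By Theorem~\ref{the:gamedepth}, a decision tree of depth $r=O(j^3\log|A|\log|B|+k)$ refutes $S(\bA,\bB)$. Label each internal node with the element that it queries. Define a structure $\bP'$ on the internal nodes by putting a tuple in $R^{\bP'}$ if its entries lie on one branch and their labels form a tuple of $R^{\bA}$. Then $\bP'$ has tree-depth at most $r$, and the labelling is a homomorphism to $\bA$. Given any map $f$ from the internal nodes to $B$, follow the branch that leaves each node $y$ through the child $f(y)$. The assignment at its leaf violates the constraint of some tuple of some $R^{\bA}$. The corresponding nodes of the branch form a tuple of $R^{\bP'}$ whose image under $f$ is not in $R^{\bB}$. Hence $\bP'\not\to\bB$.
\end{proof}

Dalmau~\cite{Dalmau} proved that the problem of deciding $\bA\to\bB$ is in NL for each fixed $\bB$ with $(j,k)$-path duality. When $\bB$ is part of the input, the existential pebble game of Kolaitis and Vardi~\cite{KV} still solves it in polynomial time. The space bound does not carry over in the same way, since storing a single relation of the game takes $|B|^j$ bits. Theorem~\ref{the:treedepth} removes the need to store relations.

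\begin{proposition}
For fixed $1\leq j\leq k$ there is a deterministic algorithm that uses space $O(\log^3m)$ on inputs $(\bA,\bB)$ of size $m$, and that correctly decides whether $\bA\to\bB$ whenever $\bB$ has $(j,k)$-path duality.
\end{proposition}

\begin{proof}
If $A$ or $B$ has fewer than two elements, try all maps. Otherwise, by Theorem~\ref{the:treedepth}, $\bA\not\to\bB$ if and only if $\Dep(S(\bA,\bB))\leq r$, where $r=C\lceil\log m\rceil^2$ and the integer $C$ depends only on $j$ and $k$. Call an assignment $f$ \emph{$i$-refutable} if it is inconsistent, or if $i>0$ and there is an element $a$ outside its domain such that every extension of $f$ to $a$ is $(i-1)$-refutable. The depth is at most $r$ exactly when the empty assignment is $r$-refutable. The recursive evaluation of this condition has depth $r$ and stores one element of $A$ and one of $B$ at each level. Consistency is tested in logarithmic additional space.
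\end{proof}

\section{Open Problems}

For $s^4\leq n\leq 2^s$, Theorems~\ref{the:main} and~\ref{the:lower} differ by a factor $O(\log^2s)$. This factor is already present between Theorems~\ref{the:search} and~\ref{the:hardchain}, so the question is to find the exact cost of locating a break in a chain.

The formulas of Theorem~\ref{the:lower} have clauses of width up to $s$, and may have as many as $n^{O(s)}$ clauses. We do not know whether the exponent $3$ is also optimal for formulas of bounded width.

Finally, one can ask how much variable space must be allowed before every formula of variable space $s$ has a refutation of length $2^{(s\log n)^{O(1)}}$. By~\cite{Razborov18} and Proposition~\ref{pro:simultaneous}, the exponent of $s$ in the answer lies between $2$ and $3$.

\begin{thebibliography}{99}

\bibitem{ABRW} M.~Alekhnovich, E.~Ben-Sasson, A.~A. Razborov, and A.~Wigderson. Space complexity in propositional calculus. \emph{SIAM J. Comput.}, 31(4):1184--1211, 2002.

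\bibitem{BN} E.~Ben-Sasson and J.~Nordstr\"om. Understanding space in proof complexity: separations and trade-offs via substitutions. In \emph{Innovations in Computer Science}, 2011. arXiv:1008.1789.

\bibitem{BerkholzN} C.~Berkholz and J.~Nordstr\"om. Supercritical space-width trade-offs for resolution. \emph{SIAM J. Comput.}, 49(1):98--118, 2020.

\bibitem{Chor} B.~Chor, O.~Goldreich, J.~H{\aa}stad, J.~Friedman, S.~Rudich, and R.~Smolensky. The bit extraction problem or $t$-resilient functions. In \emph{Proc. 26th FOCS}, pages 396--407, 1985.

\bibitem{Dalmau} V.~Dalmau. Linear Datalog and bounded path duality of relational structures. \emph{Log. Methods Comput. Sci.}, 1(1:5), 2005.

\bibitem{ET} J.~L. Esteban and J.~Tor\'an. Space bounds for resolution. \emph{Inform. and Comput.}, 171(1):84--97, 2001.

\bibitem{GTT} N.~Galesi, N.~Talebanfard, and J.~Tor\'an. Cops-robber games and the resolution of Tseitin formulas. \emph{ACM Trans. Comput. Theory}, 12(2), 2020.

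\bibitem{KV} Ph.~G. Kolaitis and M.~Y. Vardi. Conjunctive-query containment and constraint satisfaction. \emph{J. Comput. System Sci.}, 61(2):302--332, 2000.

\bibitem{Littlestone} N.~Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning}, 2:285--318, 1988.

\bibitem{Nordstrom} J.~Nordstr\"om. Pebble games, proof complexity, and time-space trade-offs. \emph{Log. Methods Comput. Sci.}, 9(3:15), 2013.

\bibitem{PR} T.~Papamakarios and A.~A. Razborov. Space characterizations of complexity measures and size-space trade-offs in propositional proof systems. In \emph{Proc. 49th ICALP}, LIPIcs 229, article 100, 2022.

\bibitem{Razborov16} A.~A. Razborov. A new kind of tradeoffs in propositional proof complexity. \emph{J. ACM}, 63(2), 2016.

\bibitem{Razborov18} A.~A. Razborov. On space and depth in resolution. \emph{Comput. Complexity}, 27(3):511--559, 2018. Also ECCC TR16-184.

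\bibitem{Urquhart} A.~Urquhart. The depth of resolution proofs. \emph{Studia Logica}, 99:349--364, 2011.

\end{thebibliography}

\end{document}
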